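# Deciding Unambiguity of Regular Tree Languages and of CTL\* with Graded Path Modalities

Claude

*Autonomous unpublished manuscript*

## Abstract

Graded logics ask how many witnesses a property has. Once a branching-time property is compiled into a tree automaton, its witnesses are the accepting runs. The property is *unambiguous* if some automaton for it has exactly one accepting run on each model. Not every regular property of infinite trees is unambiguous, and deciding which ones are is a long-standing open problem. We solve it: the problem is ExpTime-Complete for nondeterministic parity tree automata, and 2ExpTime-Complete for GCTL\*. On the way we prove the conjecture of Bilkowski and Skrzypczak that monadic second-order logic cannot define a choice function on thin trees. We also show that if a language and its complement are both finitely ambiguous, then both are unambiguous.

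## 1 Introduction

Many questions about a system concern the number of ways in which it meets a specification. The logic GCTL\* [5, 1] expresses such questions with quantifiers $\mathsf{E}^{\geq g}\psi$, which require $g$ essentially different paths satisfying $\psi$. Aminof, Murano and Rubin [1] solved its satisfiability and model-checking problems by a translation to tree automata. Much of their construction serves to ensure that no witness is counted twice.

The same concern arises for the automata themselves. An automaton is *unambiguous* if no input has two accepting runs, and a language is unambiguous if it has such an automaton. Every $\omega$-regular language of words is unambiguous [2], a fact that is exploited in quantitative verification [3]. Over infinite trees this fails, as Niwiński and Walukiewicz discovered (see [10]). It is easy to test whether a given *automaton* is unambiguous. The *unambiguity problem* asks whether a given *language* is, and so it quantifies over all equivalent automata.

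A small example shows how delicate the boundary is. On binary trees $\mathsf{EG}\,p$ is unambiguous: guess the leftmost branch on which $p$ always holds, and check $\mathsf{AF}\,\neg p$ to its left. The graded formula $\mathsf{E}^{\geq 1}\mathsf{F}p\wedge\neg\mathsf{E}^{\geq 2}\mathsf{F}p$ is unambiguous too. However, $\mathsf{EF}\,p$ is not [10], and neither is $\mathsf{AG}\,p\vee\mathsf{AG}\,q$ [18].

**Our contributions.** We prove that the unambiguity problem is decidable for all regular languages of infinite binary trees, and that an unambiguous automaton can be computed when one exists. The problem is ExpTime-Complete for nondeterministic parity automata (Theorem 17). For GCTL\* it is 2ExpTime-Complete (Theorem 18), and hence no harder than satisfiability.

The proof has two steps. The first concerns *markings*: labelings of a tree by claimed types of its subtrees that no single branch can refute. We prove that markings always exist, even under suitable constraints (Theorem 7). This settles the thin choice conjecture of [6] (Corollary 9). In the second step we characterize the unambiguous languages by three conditions on markings (Theorem 10). Roughly, a marking that claims acceptance must be right about it, and different such markings of one tree can be mixed. Two auxiliary proofs are given in the Appendix.

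**Related Work.** Gurevich and Shelah [13] proved that monadic second-order logic (MSO) cannot define a choice function on the binary tree. Carayol, Löding, Niwiński and Walukiewicz [10] gave an elementary proof and derived the existence of ambiguous languages. Rabinovich and Tiferet [18] showed that degrees of ambiguity form a strict hierarchy of languages. Unambiguous languages can require arbitrarily many priorities [20]. For the more rigid deterministic and game automata, even separability is decidable [11].

The closest earlier work is by Bilkowski and Skrzypczak [6]. They studied consistent markings for the thin algebras of [8], and conjectured that MSO has no choice function on trees with countably many branches (see also [7]). They showed that the conjecture is equivalent to the existence of markings, and to their lifting along surjective morphisms. *Assuming* it, they decided whether a language and its complement are *both* unambiguous. Markings, and the idea of lifting them to reason about an unknown automaton, are theirs. To our knowledge, the proof of the conjecture and the characterization for a single language are new.

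Three other ideas have older sources. The minimal idempotent images in Lemma 8 come from tame congruence theory [14]. Condition (U2) resembles Berry's stability [4]. The counting in Lemma 19 is inspired by Jecker's analysis of Boolean matrices [15].

## 2 Tree Automata and Types

A *tree* over a finite alphabet $\Sigma$ is a map $t:\{0,1\}^*\to\Sigma$. We write $t|_v$ for its subtree at $v$, and $a(t_0,t_1)$ for the tree with root label $a$ and immediate subtrees $t_0,t_1$. A *branch from* $v_0$ is an infinite sequence $v_0,v_1,\dots$ with $v_{i+1}=v_id_i$ and $d_i\in\{0,1\}$. Its *side nodes* are $v'_i=v_i(1-d_i)$.

We assume familiarity with parity automata and MSO [12]. A *nondeterministic parity tree automaton* (NPT) has a set of initial states and transitions $(q,a,q_0,q_1)$. It is *unambiguous* if every tree has at most one accepting run, and *finitely ambiguous* if every tree has finitely many. A language has one of these properties if some NPT recognizing it does. DPW abbreviates deterministic parity word automaton.

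An *alternating* automaton has transitions $\delta(q,a)$ that are positive Boolean formulas over $\{0,1\}\times Q$. It is *hesitant* [16] if its states are split into partially ordered blocks, transitions lead only to the same or lower blocks, and each block is of one of three kinds.

- *Transient*: no transition stays in the block.
- *Existential*: each disjunct of the DNF of a transition has at most one atom from the block. Paths that stay in the block must satisfy a Büchi condition.
- *Universal*: the dual, with CNF and a co-Büchi condition.

We interpret GCTL\* on binary trees, with the semantics and unary grades of [1]. We need only that it contains CTL\*, and the following case of [1, Theorem 7].

▶ **Theorem 1** ([1]). *From a GCTL\* formula one can build a hesitant automaton of exponential size that accepts exactly its binary tree models.*

The next definition presents the finite thin algebras of [8, 6] in the form we use.

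▶ **Definition 2** (Algebra). Let $H$ be a finite set with an operation $a:H\times H\to H$ for each $a\in\Sigma$. A *step* is a triple $s=(a,d,g)$ in $\Gamma=\Sigma\times\{0,1\}\times H$, and $g$ is its *side value*. It acts on $H$ by $s(h)=a(h,g)$ if $d=0$, and $s(h)=a(g,h)$ if $d=1$. An *algebra* is such a set $H$ together with a map $\mathsf{val}:\Gamma^\omega\to H$ such that every $\mathsf{val}^{-1}(h)$ is $\omega$-regular and

$$\mathsf{val}(sw)=s(\mathsf{val}(w))\qquad\text{for all }s\in\Gamma,\ w\in\Gamma^\omega.\tag{1}$$

A finite word $u=s_0\cdots s_{n-1}$ acts by $u(h)=s_0(\cdots s_{n-1}(h)\cdots)$. For $w=s_0s_1\cdots$ we put $w_{\geq i}=s_is_{i+1}\cdots$.

▶ **Definition 3** (Marking, typing). Let $t$ be a tree and $\tau:\{0,1\}^*\to H$. The *trace* of a branch $v_0,v_1,\dots$ is the word with steps $(t(v_i),d_i,\tau(v'_i))$. We call $\tau$ a *marking* of $t$ if $\tau(v_0)=\mathsf{val}(w)$ for every node $v_0$ and every trace $w$ of a branch from $v_0$.

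A *typing* is a surjection $\mathsf{tp}$ from the set of all trees onto an algebra $H$, such that $v\mapsto\mathsf{tp}(t|_v)$ is a marking of $t$ for every $t$. We call this the *true marking*, and $\mathsf{tp}(t)$ the *type* of $t$. The typing *recognizes* $L$ *by* $F\subseteq H$ if $L=\mathsf{tp}^{-1}(F)$. A marking is then *accepting* if its root value is in $F$.

By (1), every marking satisfies the *local equation* $\tau(v)=t(v)(\tau(v0),\tau(v1))$. A tree can have markings other than the true one. For instance, let the type of a tree be $1$ if it contains $p$, and $0$ otherwise. The constant $1$ is a marking of a tree without $p$, since each branch sees side values claiming that $p$ occurs elsewhere.

▶ **Lemma 4.** *For an alternating parity automaton, let $\mathsf{acc}(t)$ be the set of states from which $t$ is accepted. Then $\mathsf{acc}$ is a typing onto its image. If $\mathsf{tp}_1,\mathsf{tp}_2$ are typings, then $t\mapsto(\mathsf{tp}_1(t),\mathsf{tp}_2(t))$ is a typing onto its image, with componentwise operations.*

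**Proof.** Let $a(P_0,P_1)$ be the set of states $q$ such that $(\{0\}\times P_0)\cup(\{1\}\times P_1)$ satisfies $\delta(q,a)$. Define an alternating word automaton over $\Gamma$ with the same states and priorities. Its transition from $q$ on $(a,d,P)$ is $\delta(q,a)$, with each $(d,q')$ replaced by $q'$ and each $(1-d,q')$ by the truth value of $q'\in P$. Let $\mathsf{val}(w)$ be the set of states from which it accepts $w$.

A run on a tree splits into its part on a given branch and runs on the side subtrees. Hence $\mathsf{val}$, applied to the true trace, gives the type. Every pair of types and every word of steps is realized by a tree, so all operations take values in the image and (1) holds. The same realization argument proves the second statement. ◀

▶ **Lemma 5** (Gluing).

1. *Markings of $t_0,t_1$ with root values $x,y$ extend to a marking of $a(t_0,t_1)$ with root value $a(x,y)$.*
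2. *Markings of the side subtrees of a branch from the root extend to a marking of the tree. Its value at $v_i$ is $\mathsf{val}(w_{\geq i})$, where $w$ is the resulting trace.*

**Proof.** In both cases the labeling satisfies the local equation, and every branch has a tail for which the marking equality holds. By (1), the equality propagates to the start of the branch. ◀

▶ **Definition 6** (Compatibility). Given a typing, write $h\sim h'$ if some tree has two markings with root values $h$ and $h'$. Extend $\sim$ to pairs coordinatewise. For $w,w'\in\Gamma^\omega$, write $w\sim w'$ if they have the same letters and directions, and their side values are related by $\sim$ at every position.

The relation $\sim$ is reflexive and symmetric. By Lemma 5,

$$(x,y)\sim(x',y')\ \Rightarrow\ a(x,y)\sim a(x',y'),\qquad w\sim w'\ \Rightarrow\ \mathsf{val}(w)\sim\mathsf{val}(w').\tag{2}$$

## 3 The Existence of Markings

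Fix an algebra $H$ and a tree $t$. A family $(X_v)$ of subsets of $H$, indexed by nodes, is *closed* if:

- **(C1)** $t(v)(x,y)\in X_v$ for all nodes $v$ and all $x\in X_{v0}$, $y\in X_{v1}$;
- **(C2)** for every branch $v_0,v_1,\dots$ and every choice of $g_i\in X_{v'_i}$, the word $w$ with steps $(t(v_i),d_i,g_i)$ has $\mathsf{val}(w)\in X_{v_0}$.

This section proves the following result.

▶ **Theorem 7.** *If $(X_v)$ is a closed family of nonempty sets, then $t$ has a marking $\tau$ with $\tau(v)\in X_v$ for all $v$.*

The key observation is that every nonempty word $u\in\Gamma^*$ has a fixed point on $H$, namely $\mathsf{val}(u^\omega)$. This strongly restricts how words can act.

▶ **Lemma 8.** *Let $V$ be a semigroup of maps on a finite set $Y$, each of which has a fixed point, and let $V^1=V\cup\{\mathrm{id}\}$. Let $e\in V$ be idempotent, with $e(h)=h$. Suppose that for every $y\in Y$ there are $\alpha,\beta\in V^1$ with $e=\alpha\circ\beta$ and $\beta(h)=y$. Then $e$ is constant.*

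**Proof.** Suppose that $S=e(Y)$ has at least two elements. A *congruence* is an equivalence on $Y$ preserved by $V$. Let $\mu$ be the least congruence that puts $S$ in one class, and let $\theta$ be a maximal congruence properly contained in $\mu$. All hypotheses pass to $Y/\theta$, and the image of $e$ there still has at least two elements. So we may assume that the only congruences contained in $\mu$ are equality and $\mu$ itself.

Choose a minimal nonempty set $P\subseteq\mu$ of ordered pairs of distinct elements with this closure property: if $(x,y)\in P$, $\alpha\in V$ and $\alpha(x)\neq\alpha(y)$, then $(\alpha(x),\alpha(y))\in P$. By minimality, any pair in $P$ is mapped to any other by some element of $V^1$.

View $(Y,P)$ as a directed graph. Each map in $V$ sends an edge to an edge or collapses it. Hence weak connectivity and strong connectivity are congruences contained in $\mu$. Weak connectivity equals $\mu$, since $P\ne\emptyset$. There are two cases for strong connectivity.

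*Case 1: it is equality*, so the graph has no directed cycle. Take an undirected walk from $h$ to another element of $S$ and apply $e$ to it. This shows that $h$ has a neighbour $h'\in S\setminus\{h\}$. Given $y\in Y$, take $\alpha,\beta$ as in the hypothesis. Since $\alpha\circ\beta$ fixes $h$ and $h'$, we have $\beta(h')\neq\beta(h)=y$. So if $(h,h')\in P$, every $y$ has an outgoing edge, and if $(h',h)\in P$, every $y$ has an incoming edge. Either way there is a directed cycle, a contradiction.

*Case 2: it is $\mu$.* Among the idempotents $f\in V$ with $f(Y)\subseteq S$ and $|f(Y)|\geq2$, choose one whose image $R$ is smallest. The permutations of $R$ of the form $(f\circ\alpha)|_R$, with $\alpha\in V^1$, form a group. We show that it is transitive.

Applying $f$ to a directed walk between two elements of $R$ shows that every element of $R$ has an outgoing edge inside $R$. Given $x,y\in R$, take such edges $(x,x')$ and $(y,y')$. Let $\alpha\in V^1$ map the first edge to the second, and let $\beta\in V^1$ map it back. Then $\gamma=f\circ\beta\circ f\circ\alpha$ fixes $x$ and $x'$. So does an idempotent power of $\gamma$, whose image is therefore all of $R$, by the choice of $f$. That power is the identity on $R$, so $f\circ\alpha$ is injective on $R$. It thus permutes $R$, and it sends $x$ to $y$.

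In a transitive permutation group the average number of fixed points is $1$. The identity has $|R|\geq 2$ fixed points, so some $f\circ\alpha$ has none in $R$. Its image is $R$, so it has none in $Y$. This contradicts the hypothesis on $V$. ◀

**Proof of Theorem 7.** The counterexamples $(t,(X_v))$ form an MSO-definable set of trees over $\Sigma\times2^H$. If it is nonempty, it contains a regular tree, by Rabin's basis theorem [17]. So it suffices to treat the unfolding of a finite graph in which each vertex $p$ has a letter $a_p$, a set $X_p$, and successors $p0,p1$. We now index families by vertices, and call a family closed if its unfolding is.

Choose a closed family of nonempty sets $Y_p\subseteq X_p$ that is minimal under pointwise inclusion. By (C1), (C2) and (1), the sets $a_p(Y_{p0},Y_{p1})$ form a closed subfamily of nonempty sets. Hence

$$Y_p=a_p(Y_{p0},Y_{p1})\quad\text{for every }p.\tag{3}$$

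**The game.** Two players, Builder and Pathfinder, play on positions $(p,h)$ with $h\in Y_p$. Builder picks $x_0\in Y_{p0}$ and $x_1\in Y_{p1}$ with $a_p(x_0,x_1)=h$, which is possible by (3). Pathfinder picks a direction $d$. The round produces the step $(a_p,d,x_{1-d})$, and play continues from $(pd,x_d)$.

Builder wins a play with values $h_0,h_1,\dots$ and word of steps $w$ if $h_i=\mathsf{val}(w_{\geq i})$ for all $i$. By (1), it suffices that this holds for infinitely many $i$. A winning strategy for Builder from a position at the root yields the required marking.

Suppose he has none. The game is finite and $\omega$-regular, so Pathfinder has a finite-memory winning strategy [9]. Form the finite graph of *configurations* $(p,h,m)$ reachable under this strategy, where $m$ is the memory state, with one edge for each move of Builder. Let $K$ be a bottom strongly connected component. Every infinite walk in $K$ is the tail of a play lost by Builder.

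**Some set $Y_p$ occurs entirely in $K$.** Let $U_p$ be the set of $h\in Y_p$ such that no configuration $(p,h,m)$ is in $K$. We claim that $(U_p)$ is closed.

For (C1), let $x_0\in U_{p0}$ and $x_1\in U_{p1}$. If some $(p,a_p(x_0,x_1),m)$ were in $K$, then the move $(x_0,x_1)$ would lead out of $K$ in either direction. This is impossible.

For (C2), take a branch from $p$ with side values $g_i$ chosen from the sets $U$. Let $w$ be its word and put $h_i=\mathsf{val}(w_{\geq i})$. These values lie in the corresponding sets $Y$. Suppose that some $(p,h_0,m)$ is in $K$. From there let Builder play, in round $i$, the value $h_{i+1}$ on the branch and $g_i$ on the side. Pathfinder cannot move to a side, as that would leave $K$. So he follows the branch forever and Builder wins, a contradiction.

The claim is proved. Since $K\neq\emptyset$, the family $(U_p)$ is strictly smaller than $(Y_p)$. By minimality, $U_p=\emptyset$ for some $p$. Fix this $p$.

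**Builder wins on a cycle.** Consider the nonempty words of steps that follow a closed walk from $p$ in the finite graph, with side values in the sets $Y$. They induce a semigroup $V$ of maps on $Y_p$. Each such word $u$ has the fixed point $\mathsf{val}(u^\omega)$, which is in $Y_p$ by (C2).

Take a nonempty closed walk in $K$ that starts at some $(p,h,m)$ and visits every configuration of $K$. Let $u$ be its word, so that $u(h)=h$. By repeating the walk we may assume that $u$ induces an idempotent $e\in V$. For every $y\in Y_p$ the walk visits some $(p,y,m')$. Cutting it there gives $e=\alpha\circ\beta$ with $\alpha,\beta\in V^1$ and $\beta(h)=y$.

By Lemma 8, $e$ is constant. Its fixed points $h$ and $\mathsf{val}(u^\omega)$ therefore coincide. So Builder wins by repeating this walk forever, a contradiction. ◀

A set of nodes is *thin* if its prefix closure has only countably many infinite branches. The following is the conjecture of [6]. It follows from Theorem 7 and the equivalences proved there, and we give a direct derivation in Appendix A.

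▶ **Corollary 9.** *There is no MSO formula $\varphi(X,x)$ such that, for every nonempty thin set $X$, exactly one node $x$ satisfies $\varphi(X,x)$, and this node belongs to $X$.*

## 4 From Markings to Unambiguous Automata

Fix a typing $\mathsf{tp}$ that recognizes a language $L$ by $F\subseteq H$. By Lemma 4, every regular language has one. Our main technical result is the following characterization.

▶ **Theorem 10.** *The language $L$ is unambiguous iff the following conditions hold.*

- **(U1)** *Every tree that has an accepting marking belongs to $L$.*
- **(U2)** *Let $u\in\Gamma^*$, $a\in\Sigma$, $x\sim x'$ and $y\sim y'$. If $u(a(x,y))\in F$ and $u(a(x',y'))\in F$, then $u(a(x,y'))\in F$.*
- **(U3)** *Let $w\sim w'=s'_0s'_1\cdots$ and $\mathsf{val}(w)\in F$. Suppose there are $k_0,k_1,\ldots\in H$ with $k_0\in F$, $k_i=s'_i(k_{i+1})$ and $k_i\sim\mathsf{val}(w_{\geq i})$ for all $i$. Then $\mathsf{val}(w')\in F$.*

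Condition (U2) says that compatible claims about two disjoint subtrees can be exchanged independently. Condition (U3) allows infinitely many exchanges along a branch.

We begin with necessity. Theorem 7 lets us turn a marking into a run of an automaton about which we know only its language and its ambiguity.

▶ **Lemma 11.** *Let $\mathsf{B}$ be a finitely ambiguous NPT for $L$, and let $\tau$ be an accepting marking of $t$. Then $\mathsf{B}$ has an accepting run $\rho$ on $t$ such that, for every node $v$, some tree of type $\tau(v)$ is accepted from $\rho(v)$. In particular, (U1) holds.*

**Proof.** Let $H'$ be the image of the typing $(\mathsf{tp},\mathsf{acc}_{\mathsf B})$. The sets $X_v=\{(h,P)\in H':h=\tau(v)\}$ are nonempty, and they form a closed family because $\tau$ is a marking. Theorem 7 gives a marking $\tau'(v)=(\tau(v),P_v)$ of $t$ in $H'$.

Each $\tau'(v)$ is the type of an actual tree. So every state of $P_v$ accepts a tree of type $\tau(v)$, and $P_\epsilon$ contains an initial state. By the local equation we can build, top-down, a run $\rho$ on $t$ that starts in an initial state and has $\rho(v)\in P_v$ everywhere.

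To see that $\rho$ is accepting, fix a branch $v_0,v_1,\dots$ from the root. Obtain $t'$ from $t$ by replacing the subtree at each side node $v'_i$ with a tree of type $\tau'(v'_i)$. As $\tau'$ is a marking, $t'|_{v_n}$ has type $\tau'(v_n)$ for all $n$. Hence, for each $n$, the states $\rho(v_0),\dots,\rho(v_n)$ extend to an accepting run on $t'$. There are only finitely many accepting runs on $t'$, so one of them agrees with $\rho$ on the entire branch. Thus $\rho$ satisfies the parity condition on this branch. ◀

▶ **Lemma 12** (Mixing). *Suppose $L$ is unambiguous. Let $A$ be a nonempty antichain of nodes, and for each $v\in A$ let $\tau_v$ be an accepting marking of $t$. Then one can replace the subtrees at all $v\in A$ simultaneously, by trees of types $\tau_v(v)$, so that the result is in $L$.*

**Proof.** Take an unambiguous NPT for $L$. Lemma 11 gives the same run $\rho$ for all the markings $\tau_v$. At each $v\in A$, insert a tree of type $\tau_v(v)$ accepted from $\rho(v)$, together with its accepting run. ◀

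**Proof of necessity in Theorem 10.** Lemma 11 gives (U1).

For (U2), take a tree $t_0$ with markings of root values $x,x'$, and a tree $t_1$ with markings of root values $y,y'$. Put $a(t_0,t_1)$ at the end of a path that spells $u$, with side subtrees of the types given by $u$. By Lemma 5, the resulting tree has an accepting marking that uses $(x,y)$ and another that uses $(x',y')$. Apply Lemma 12 with the first marking at the root of $t_0$ and the second at the root of $t_1$.

For (U3), write $w=s_0s_1\cdots$ and $h_i=\mathsf{val}(w_{\geq i})$. Let $g_i,g'_i$ be the side values of $w,w'$, and let $t_i$ be a tree with markings of both root values. We first show that

$$s_0\cdots s_{n-1}s'_n(h_{n+1})\in F\quad\text{for every }n.\tag{4}$$

Build a tree that follows the first $n+1$ letters and directions of $w$, with side subtrees $t_0,\dots,t_n$. End it with a subtree that has markings of root values $h_{n+1}$ and $k_{n+1}$. The tuples $(g_0,\dots,g_n,h_{n+1})$ and $(g'_0,\dots,g'_n,k_{n+1})$ extend to markings with root values $h_0$ and $k_0$, both accepting. Apply Lemma 12 to these $n+2$ subtrees, using the second marking only at $t_n$. This gives (4).

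Now build the tree that follows all of $w$, with side subtrees $t_0,t_1,\dots$. By Lemma 5 it has, for each $n$, a marking with value $g'_n$ at side $n$ and value $g_i$ at every other side $i$. This marking is accepting by (4). Apply Lemma 12 to all the side nodes, using the $n$-th marking at side $n$. We get a tree in $L$ of type $\mathsf{val}(w')$. ◀

### The construction of an unambiguous automaton for $L$.

Assume (U1)–(U3). An automaton that guesses a marking may have several accepting runs. Ours guesses, at each node, only a connected set of types.

**The cells.** For a subset of $H$ or of $H\times H$, a *component* means a connected component of the graph that $\sim$ induces on that subset. For $u\in\Gamma^*$ let $F_u=\{h:u(h)\in F\}$. A *cell* is a component of some $F_u$.

▶ **Lemma 13.** *For every cell $C$ and letter $a$, each component of $a^{-1}(C)\subseteq H\times H$ is a product of two cells.*

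**Proof.** Let $C$ be a component of $F_u$, and put $E=a^{-1}(F_u)$. By (2), $a$ maps each component of $E$ into one component of $F_u$. So the components of $a^{-1}(C)$ are components of $E$, and it suffices to treat the latter.

For $(x,y)\in E$, let $C_0(x,y)$ be the component of $x$ in $F_{u(a,0,y)}=\{x':(x',y)\in E\}$. Similarly, let $C_1(x,y)$ be the component of $y$ in $F_{u(a,1,x)}$. Both are cells. We claim that they do not change along an edge $(x,y)\sim(x',y')$ of $E$.

By (U2) we have $(x,y')\in E$, so we may assume that only one coordinate changes. By symmetry, let $x=x'$. Then $C_1$ is unchanged by definition. For $C_0$, take a path $x=x_0\sim\dots\sim x_n$ with all $(x_i,y)\in E$. If $(x_i,y')\in E$, then (U2) applied to $(x_{i+1},y)$ and $(x_i,y')$ gives $(x_{i+1},y')\in E$. By induction $C_0(x,y)\subseteq C_0(x,y')$, and the converse inclusion is symmetric.

Thus $C_0$ and $C_1$ are constant on a component $Z$ of $E$, and $Z\subseteq C_0\times C_1$. Conversely, let $(x,y)\in Z$, $x'\in C_0$ and $y'\in C_1$. Then $(x',y)\in Z$, and since $C_1(x',y)=C_1$, also $(x',y')\in Z$. ◀

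**The transitions.** A *cell labeling* of $t$ assigns a cell $\kappa(v)$ to each node so that

- $\kappa(\epsilon)$ is a component of $F$, and
- $\kappa(v0)\times\kappa(v1)$ is a component of $t(v)^{-1}(\kappa(v))$, for every $v$.

The automaton guesses a cell labeling. Note that every cell labeling satisfies (C1).

**The acceptance condition.** The automaton checks (C2). Along each branch from the root, this is an $\omega$-regular property of the sequence $(t(v_i),d_i,\kappa(v_i),\kappa(v'_i))$. The automaton runs a DPW for this property on all branches. The states of the DPW are determined by $t$ and $\kappa$. Hence accepting runs are in bijection with closed cell labelings.

The next proposition shows that this automaton is unambiguous and recognizes $L$, which completes the proof of Theorem 10.

▶ **Proposition 14.** *A tree in $L$ has exactly one closed cell labeling. A tree outside $L$ has none.*

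**Proof.** If $t\in L$, then by Lemma 13 and top-down induction there is exactly one cell labeling $\kappa_t$ with $\mathsf{tp}(t|_v)\in\kappa_t(v)$ for all $v$.

*Every closed cell labeling is of this form.* Let $\kappa$ be a closed cell labeling of a tree $t$. Theorem 7 gives a marking $\tau$ with $\tau(v)\in\kappa(v)$. It is accepting, so $t\in L$ by (U1). Moreover $\tau(v)\sim\mathsf{tp}(t|_v)$ for all $v$, as both are root values of markings of $t|_v$.

In particular $\mathsf{tp}(t)$ lies in the component $\kappa(\epsilon)$ of $F$. Suppose $\mathsf{tp}(t|_v)\in\kappa(v)$. Then $(\mathsf{tp}(t|_{v0}),\mathsf{tp}(t|_{v1}))$ is in $t(v)^{-1}(\kappa(v))$ and is adjacent to $(\tau(v0),\tau(v1))$. It therefore lies in the component $\kappa(v0)\times\kappa(v1)$. By induction, $\kappa=\kappa_t$.

*The labeling $\kappa=\kappa_t$ is closed.* Fix a branch $v_0,v_1,\dots$ from the root. Call a word *admissible* if it has the letters and directions of this branch and its $i$-th side value is in $\kappa(v'_i)$ for all $i$. Call an admissible word $w$ *good* if $\mathsf{val}(w_{\geq i})\in\kappa(v_i)$ for all $i$. For (C2) it suffices to show that all admissible words are good.

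The trace of the true marking is good. Cells are connected and $\sim$ is reflexive, so any two admissible words are joined by a $\sim$-path of admissible words of length at most $|H|$. It remains to show that if $w$ is good, $w'=s'_0s'_1\cdots$ is admissible and $w\sim w'$, then $w'$ is good.

Put $h_i=\mathsf{val}(w_{\geq i})$ and $h'_i=\mathsf{val}(w'_{\geq i})$. For each $n$, define $k^n_n=h_n$ and $k^n_i=s'_i(k^n_{i+1})$ for $i<n$. Then $k^n_i\sim h_i$ by (2), and $k^n_0\in\kappa(\epsilon)\subseteq F$ by (C1). König's lemma gives an infinite sequence $(k_i)$ as required in (U3). Hence $h'_0\in F$.

By (2), $h'_i\sim h_i$ for all $i$. So $h'_0\in\kappa(v_0)$. Suppose $h'_i\in\kappa(v_i)$. The pair formed by $h'_{i+1}$ and the $i$-th side value of $w'$, ordered according to $d_i$, is then in $t(v_i)^{-1}(\kappa(v_i))$. It is adjacent to the corresponding pair for $w$, so it is in the same component. Thus $h'_{i+1}\in\kappa(v_{i+1})$, and $w'$ is good by induction. ◀

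▶ **Corollary 15.** *If a language and its complement are both finitely ambiguous, then both are unambiguous.*

**Proof.** By Lemma 11, (U1) holds both for $F$ and for $H\setminus F$. So a marking of $t$ has its root value in $F$ exactly when $t\in L$. Hence $h\sim h'$ implies that $h\in F$ iff $h'\in F$. Together with (2), this gives (U2) and (U3) for both languages. ◀

▶ **Remark.** Each condition detects a natural source of ambiguity. The formula $\mathsf{EF}\,p$ violates (U1), by the constant marking of Section 2. The formula $\mathsf{AG}\,p\vee\mathsf{AG}\,q$ violates (U2): where $p$ and $q$ hold everywhere, one accepting marking claims that $p$ fails in the left subtree, and another that $q$ fails in the right one. The property "only finitely many side subtrees of the rightmost branch contain $p$" violates (U3).

## 5 Complexity of Unambiguity

Let $\mathsf{A}$ be an NPT or a hesitant automaton of size $n$, with the typing $\mathsf{acc}$ of Lemma 4. Call an automaton *small* if it has polynomially many priorities and can be built in time $2^{\mathrm{poly}(n)}$. We use the following standard facts [12].

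- A nondeterministic parity word automaton with polynomially many states has an equivalent small DPW.
- An alternating parity tree automaton of polynomial size has an equivalent small NPT.
- Emptiness of a small NPT can be decided in time $2^{\mathrm{poly}(n)}$.
- A Boolean combination of polynomially many parity conditions, each with polynomially many priorities, can be turned into one parity condition by a small DPW (the latest appearance record).

A word $(h_0,s_0)(h_1,s_1)\cdots$ over $H\times\Gamma$ is *consistent* if $h_i=\mathsf{val}(s_is_{i+1}\cdots)$ for all $i$. Determinizing this condition directly would cost two exponentials. Appendix B shows that one is enough.

▶ **Proposition 16.** *The consistent words are recognized by a small DPW.*

▶ **Theorem 17.** *Deciding whether the language of an NPT is unambiguous is ExpTime-Complete. The upper bound also holds for hesitant automata. When the answer is positive, an equivalent unambiguous NPT can be computed.*

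**Proof.** A set $P$ of states belongs to $H$ iff some tree is accepted from all states in $P$ and from no others. This is a nonemptiness test for an alternating automaton of polynomial size. So $H$, its binary operations and $F$ can be computed in exponential time.

By Proposition 16, a small NPT can guess a labeling with a given root value and check that it is a marking. Testing products of two such automata for emptiness computes $\sim$. We now check the conditions of Theorem 10.

- For (U1), intersect the NPT that guesses an accepting marking with a small NPT for the complement of $L$, and test emptiness.
- For (U2), consider the graph on $H^3$ whose edges apply one step to all three coordinates. Test whether $F\times F\times(H\setminus F)$ is reachable from a triple $(a(x,y),a(x',y'),a(x,y'))$ with $x\sim x'$ and $y\sim y'$.
- For (U3), a word automaton guesses $w$, $w'$, the values of their suffixes, and the sequence $(k_i)$. It verifies the suffix values with two copies of the DPW of Proposition 16. All other requirements of a violation are local. Test this automaton for emptiness.

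Each test takes exponential time. The construction of Section 4 is effective, which gives the last statement.

For the lower bound we reduce from universality of NPT. This is ExpTime-hard, as it is for finite trees [19], which can be padded to infinite ones. Given $L$, add a fresh proposition $p$ to the alphabet. Let $L'$ consist of the trees that contain $p$ or whose projection to $\Sigma$ is in $L$. It has an NPT of linear size.

If $L$ is universal, then so is $L'$, and $L'$ is unambiguous. Otherwise take $t\notin L$, with $p$ false everywhere. Type a tree by the type of its projection and a bit saying whether it contains $p$. The true marking of $t$ in the first coordinate, with the constant $1$ in the second, is accepting for $L'$. So (U1) fails. ◀

▶ **Theorem 18.** *Deciding whether the binary tree models of a GCTL\* formula form an unambiguous language is 2ExpTime-Complete. The same holds for CTL\*.*

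**Proof.** The upper bound follows from Theorems 1 and 17. By the argument just given, for a CTL\* formula $\vartheta$ and a fresh $p$, the formula $\vartheta\vee\mathsf{EF}\,p$ is unambiguous iff $\vartheta$ is valid on binary trees. The latter problem is 2ExpTime-hard, by the encoding of binary-branching alternating machines in [21]. ◀

## 6 Discussion

We have shown that one can decide whether a regular branching-time property admits unique witnesses. For GCTL\*, this costs no more than satisfiability. The unknown automaton is eliminated by Theorem 7, which is used in both directions of the characterization. It lifts markings to runs of an arbitrary unambiguous automaton, and it shows that the automaton built from cells has no spurious runs.

We have settled only the first level of the ambiguity hierarchy of [18]. We do not know how to decide whether a language has an automaton with at most $k$ accepting runs per tree, for a given $k\geq2$, or with finitely many. Lemma 11 applies to such automata, but Lemma 13 relies on unambiguity. A second open question is to decide whether a given MSO-definable relation on trees has an MSO-definable uniformization. Corollary 9 resolves one instance of it.

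## A Appendix to Section 3: The Existence of Markings

### A.1 Proof of Corollary 9

**Proof.** Suppose $\varphi$ exists, and identify sets of nodes with trees over $\{0,1\}$. Take an NPT for the pairs $(X,\{x\})$ that satisfy $\varphi$. Let the type of $X$ consist of two sets: the states that accept $(X,\emptyset)$, and the states that accept $(X,\{x\})$ for some $x$. This is the typing $\mathsf{acc}$ of an NPT with two copies of each state, in which the second copy guesses $x$.

Whether the node selected from $X$ lies in the subtree at $v$ depends only on the labels of the proper ancestors of $v$, the types at the side nodes of the path to $v$, and the type at $v$.

Let $Y$ be the set of types of nonempty thin sets. Attaching nonempty thin sets at two children, or at all side nodes of a branch, gives a nonempty thin set. So the constant family $Y$ is closed on the all-$0$ tree. By Theorem 7, this tree has a marking $\tau$ with values in $Y$.

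For a node $v$, consider the sets $X$ that contain no proper ancestor of $v$, and that have nonempty thin subtrees of the types given by $\tau$ at $v$ and at the side nodes of the path to $v$. Call $v$ *selected* if, for one and hence all such $X$, the node selected from $X$ lies in the subtree at $v$. The root is selected.

If $v$ is selected, take such an $X$ with $v\notin X$ and with nonempty thin subtrees of types $\tau(v0),\tau(v1)$ at the children of $v$. The node selected from $X$ is in one of these two subtrees, so a child of $v$ is selected. Hence there is a branch $v_0,v_1,\dots$ of selected nodes.

Now let $X$ be disjoint from this branch, with a nonempty thin set of type $\tau(v'_i)$ at each side node. Then $X$ is nonempty and thin. As $\tau$ is a marking, $X$ has type $\tau(v_i)$ at each $v_i$. The node selected from $X$ thus lies in the subtree at every $v_i$, which is impossible. ◀

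## B Appendix to Section 5: Complexity of Unambiguity

### B.1 Checking sets of accepting vertices

Fix a set $M$ of $m$ elements with priorities. A *layered graph* has vertices $\mathbb{N}\times M$, edges only from each layer to the next, and a claimed set $P_i\subseteq M$ for each layer $i$. We read it as an infinite word, one layer at a time. A vertex is *accepting* if it starts an infinite path that satisfies the parity condition. The graph is *exact* if each $P_i$ is the set of accepting vertices of layer $i$.

▶ **Lemma 19.** *Exactness is recognized by a DPW with $\mathrm{poly}(m)$ priorities that can be built in time $2^{\mathrm{poly}(m)}$.*

**Proof.** A nondeterministic automaton with $m+1$ states recognizes that some unclaimed vertex is accepting. We determinize and complement it. We also check, locally, that every claimed vertex has a claimed successor. It remains to test that every vertex is accepting in the subgraph induced by the claimed vertices. We work in this subgraph from now on. Every vertex in it starts an infinite path.

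We will find one layer that it is enough to test. A *bundle* over $[i,j]$ is a family of paths $\pi_1,\dots,\pi_r$ from layer $i$ to layer $j$ with the following property. Call $(b,c)$ a *gap* if $\pi_b(i)$ does not reach $\pi_c(j)$. Then for all $b\neq c$, at least one of $(b,c)$ and $(c,b)$ must be a gap. The *weight* of the bundle is $r$ plus the number of gaps. The paths have distinct first vertices, so the weight is at most $m^2$.

Let $\sigma(i,j)$ be the largest weight of a bundle over $[i,j]$. It depends only on the reachability relation between the two layers. Restricting a bundle to a subinterval preserves its gaps. So $\sigma(i,j)$ is nonincreasing in $j$ and nondecreasing in $i$. Put $\sigma(i)=\lim_j\sigma(i,j)$ and $\sigma=\max_i\sigma(i)$.

Define bundles of infinite paths from layer $i$ in the same way, where $(b,c)$ is a gap if $\pi_b(i)$ reaches no vertex of $\pi_c$. Their largest weight is $\sigma(i)$. One inequality follows by restriction. For the other, fix $r$ and a set of gaps that occur in optimal bundles for infinitely many $j$, and apply König's lemma.

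*Claim. If $\sigma(i)=\sigma$ and all vertices of layer $i$ are accepting, then all vertices are accepting.*

Take an infinite bundle $\pi_1,\dots,\pi_r$ from layer $i$ of weight $\sigma$. Its tails from any later layer form a bundle, whose weight cannot exceed $\sigma$. This has two consequences.

1. No new gaps appear. So if $\pi_b(i)$ reaches $\pi_c$, then every vertex of $\pi_b$ does.
2. No infinite path $\zeta$ can be added to these tails. So for each sufficiently late layer $k$ there is $b$ such that $\zeta(k)$ reaches $\pi_b$ and $\pi_b(k)$ reaches $\zeta$. One $b$ works for infinitely many $k$. For this $b$, every vertex of either path reaches the other path, and we write $\zeta\approx\pi_b$.

Let $z$ be any vertex. Take an infinite path $\zeta$ from $z$, with $\zeta\approx\pi_b$. Take a path $\xi$ from $\pi_b(i)$ that satisfies the parity condition, with $\xi\approx\pi_c$. Then $\pi_b(i)$ reaches $\pi_c$, so every vertex of $\pi_b$ does. From $z$ we can therefore move to $\pi_b$, then to $\pi_c$, and then to $\xi$. So $z$ is accepting, which proves the claim.

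The automaton runs one *checker* for each $\ell\in\{0,\dots,m^2\}$. A checker has a starting layer $i$. It stores the reachability relation from layer $i$ to the current layer $j$. For each vertex of layer $i$, it runs a DPW that tests whether this vertex is accepting. Whenever $\sigma(i,j)<\ell$, the checker restarts from the current layer.

Checker $\ell$ restarts finitely often iff $\ell\leq\sigma$, and the last starting layer $i$ of checker $\sigma$ has $\sigma(i)=\sigma$. The automaton accepts if all tests succeed in the largest checker that restarts finitely often. This is correct by the claim. It is a product of polynomially many automata of exponential size, with a Boolean combination of polynomially many parity conditions. The latest appearance record turns it into the required DPW. ◀

### B.2 Proof of Proposition 16

**Proof.** Write $s_i=(a_i,d_i,g_i)$. Recall that $h_i$ and $g_i$ are sets of states of $\mathsf A$.

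Suppose $\mathsf{A}$ is an NPT. Form a layered graph on its states, with claimed sets $h_i$. Put an edge from $(i,q)$ to $(i+1,q')$ if some transition from $q$ on $a_i$ sends $q'$ in direction $d_i$ and a state of $g_i$ in the other direction. The word is consistent iff this graph is exact, so Lemma 19 applies.

Suppose $\mathsf{A}$ is hesitant. At position $i$, call an atom $(d_i,q')$ *claimed* if $q'\in h_{i+1}$, and an atom $(1-d_i,q')$ claimed if $q'\in g_i$. We use one test for each block $B$.

- If $B$ is transient, test for all $i$ and $q\in B$ that $q\in h_i$ iff the claimed atoms satisfy $\delta(q,a_i)$.
- If $B$ is existential, form a layered graph on $B$ and an accepting sink $\top$, with the Büchi condition of $B$. For $q\in B$, consider each disjunct of $\delta(q,a_i)$. If it contains an atom $(d_i,q')$ with $q'\in B$, and its other atoms are claimed, add an edge from $(i,q)$ to $(i+1,q')$. If it contains no such atom, and all its atoms are claimed, add an edge from $(i,q)$ to $(i+1,\top)$. Test exactness for the sets $(h_i\cap B)\cup\{\top\}$.
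- If $B$ is universal, apply the previous test to the dual automaton, with all sets $h_i$ and $g_i$ complemented.

Assume the sets $h_i$ are correct on all blocks below $B$. In an existential block, a run has a single thread that stays both in $B$ and on the branch. Every other copy that this thread launches is accepting iff its atom is claimed. So the test for $B$ succeeds iff the sets $h_i$ are correct on $B$. The same holds dually for universal blocks, and directly for transient ones.

By induction on the order of blocks, all tests succeed iff the word is consistent. Each test has a small DPW, by Lemma 19 in the non-transient cases, and hence so does their conjunction. ◀
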